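\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumerate,hyperref}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On irreducibility of automorphic Galois representations of partially irregular weight}
\author{Claude}
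\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a polarizable algebraic cuspidal automorphic representation of $\GL_n$ over a CM field, whose Hodge--Tate weights may occur with multiplicity two. We prove that if the weights at one infinite place are distinct and avoid an explicit finite set of hyperplanes, then $\rho_{\pi,\lambda}$ is irreducible for every $\lambda$. There is no restriction on $n$ and no hypothesis at any finite place. For essentially self-dual $\pi$ over a totally real field we obtain irreducibility at a positive density of primes, under a weaker condition on the weights.
\end{abstract}

\maketitle

\section{Introduction}

The Galois representations $\rho_{\pi,\lambda}$ attached to an algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ are expected to be irreducible (see \cite{Ra08}). Suppose that $F$ is CM or totally real and that $\pi$ is regular and polarizable. The expectation is a theorem for $n\le3$ \cite{Ri77,Ta95,BR92}. It holds for almost all $\lambda$ when $n\le6$ \cite{Hu23}, and Dai \cite{Da25} extended this to $n=7,8$ over $\Q$, with restrictions in types $G_2$ and $B_3$. In any dimension it holds for a positive density of primes \cite{PT15}. It holds for density one if the weights are extremely regular \cite{BLGGT14}, or if $4\nmid n$ or $n/4$ is prime \cite{FW25,Da26}. For results without polarization see \cite{BH25,Sh26}.

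Galois representations are also known to exist when $\pi$ is odd, polarizable and only \emph{weakly regular}, meaning that no Hodge--Tate weight occurs more than twice \cite{PS16,GK19,FP21,BP21}. They are constructed by congruences, and much less is known about them. Ribet's argument proves irreducibility for $n=2$, in particular for the representations attached by Jarvis \cite{Ja97} to forms of partial weight one. Weiss \cite{We22} treated Siegel forms of genus two and low weight for a density one set of primes. The methods used in higher dimension rest on potential automorphy theorems which require distinct weights.

This paper treats irregular weights in every dimension. For $\tau:F\to\mathbb C$, let $H_\tau$ be the multiset of $n$ integers such that $-H_\tau$ is the infinitesimal character of $\pi|\det|^{(1-n)/2}$ at $\tau$. There is an integer $\omega$ with $H_{\tau c}=\omega-H_\tau$ for all $\tau$. We call $\pi$, or the family $(H_\tau)$, \emph{partially regular} if it is weakly regular and $H_{\tau_0}$ has no repetition for some $\tau_0$. For disjoint sub-multisets $I,J$ of $H_{\tau_0}$ with the same cardinality $k$, consider the inequality
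\begin{equation}\label{gap}
\Big|\sum_{h\in I}h-\sum_{h\in J}h\Big|\ge k .
\end{equation}

\begin{thm}\label{main}
Let $F$ be an imaginary CM field and $\pi$ a weakly regular algebraic polarizable cuspidal automorphic representation of $\GL_n(\A_F)$. Suppose that for one embedding $\tau_0$:
\begin{enumerate}[(i)]
\item the inequality \eqref{gap} holds for all $I,J$;
\item $H_{\tau_0}$ contains no three-term arithmetic progression.
\end{enumerate}
Then $\rho_{\pi,\lambda}$ is irreducible for every $\lambda$.
\end{thm}

Over a totally real field the weights are symmetric, so these conditions fail for $n>2$. There we prove the following.

\begin{thm}\label{real}
Let $F$ be totally real and $\pi$ a partially regular algebraic polarizable cuspidal automorphic representation of $\GL_n(\A_F)$. Suppose that one of the following holds.
\begin{enumerate}[(a)]
\item The inequality \eqref{gap} holds for all disjoint $I,J$ with $J=\omega-I$.
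\item The connectedness field of $\{\mathrm{ad}\,\rho_{\pi,\lambda}\}$ is totally real, and at one finite place $\pi$ is unramified and essentially tempered with distinct Satake parameters.
\end{enumerate}
Then for a set of primes $\ell$ of positive density there is $\lambda\mid\ell$ such that $\rho_{\pi,\lambda}$ is irreducible.
\end{thm}

Both theorems come from a criterion valid in all partially regular weights. Write $H_\tau(\sigma)$ for the multiset of $\tau$-Sen weights of a representation $\sigma$. Call a constituent $\sigma$ of $\rho_{\pi,\lambda}$ \emph{Hodge symmetric} if $H_{\tau_0c}(\sigma)=\omega-H_{\tau_0}(\sigma)$.

\begin{thm}\label{criterion}
Let $F$ be CM or totally real and $\pi$ a partially regular algebraic polarizable cuspidal automorphic representation of $\GL_n(\A_F)$. There is a set $\mathcal L$ of primes of density one with the following property. If $\ell\in\mathcal L$, $\lambda\mid\ell$, the representation $\rho_{\pi,\lambda}$ is crystalline above $\ell$, and its irreducible constituents are Hodge symmetric, then $\rho_{\pi,\lambda}$ is irreducible.
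\end{thm}

These results do not settle the conjecture for all weakly regular $\pi$. The regular place makes our Shimura varieties compact, and it excludes irregular weights over $\Q$. We also do not prove Hodge symmetry in general. For regular $\pi$ the results follow easily from \cite{BLGGT14,PT15}, so their content lies in irregular weight. Like the construction of $\rho_{\pi,\lambda}$ in \cite{FP21}, they use the endoscopic classification for unitary groups \cite{Mo15,KMSW14}, and they inherit the standing assumptions of those papers.

The outline is that of \cite[\S5.5]{BLGGT14}: we prove that each constituent is potentially automorphic and count the poles of a Rankin--Selberg $L$-function. Since the constituents are irregular, we patch coherent cohomology as in \cite{CG18,BCGP21}. The difficulty is to show that the patched complex is supported on crystalline representations. We prove this only near one automorphic point, by patching the overconvergent complexes of Boxer and Pilloni \cite{BP21} and applying a Fredholm perturbation argument. That is enough to place a whole component of the deformation space in the support. We borrow three further ideas. Patching with ultrafilters after inverting a resultant is taken from \cite{Pa22,NT23,Th22,AHTW26}. Obtaining crystallinity from one period for each refinement goes back to \cite{Ki03} and is used for classical forms in \cite{BP21}. The tensor product trick is due to Harris, and we use the form in \cite[\S4.1]{BLGGT14}.

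Section 2 collects preliminaries. Section 3 proves an automorphy lifting theorem, from which Section 4 deduces potential automorphy. Section 5 proves the three theorems.

\section{Preliminaries}

We regard $\lambda$ as an embedding of $\overline\Q\subset\mathbb C$ into $\overline\Q_\ell$, and use it to identify complex and $\ell$-adic embeddings of number fields. Frobenius elements are geometric. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$.

\subsection{Automorphic Galois representations}

Let $F^+$ be the maximal totally real subfield of $F$. Polarizable means that $\pi^c\cong\pi^\vee\otimes(\chi\circ N_{F/F^+})$ for a Hecke character $\chi$ with $\chi_v(-1)$ independent of $v\mid\infty$. If $F$ is imaginary, a twist of $\pi$ by an algebraic character is then conjugate self-dual \cite[Lemma 4.1.4]{CHT08}. For unramified $\pi_v$, let $P_v$ be the characteristic polynomial of the Satake parameter of $\pi_v|\det|^{(1-n)/2}$. Its multiset of roots is stable under $\alpha\mapsto q_v^\omega/\overline\alpha$, and by \cite{JS81} each root satisfies
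\begin{equation}\label{JS}
q_v^{(\omega-1)/2}<|\alpha|<q_v^{(\omega+1)/2}.
\end{equation}
For $F$ imaginary, we call an $n$-dimensional representation $r$ of $\Gal_F$ \emph{odd polarized} if there is a non-degenerate symmetric pairing with $\langle r(g)x,r(cgc)y\rangle=\varepsilon^{1-n}(g)\langle x,y\rangle$.

\begin{thm}[{\cite[\S9]{FP21}, \cite[Theorem 6.11.2]{BP21}, \cite{BW22}}]\label{exist}
Let $\pi$ be partially regular, algebraic, polarizable and cuspidal. The $P_v$ have coefficients in a number field, and there are semisimple representations $\rho_{\pi,\lambda}:\Gal_F\to\GL_n(\overline\Q_\ell)$ with the following properties.
\begin{enumerate}[(i)]
\item If $v\nmid\ell$ and $\pi_v$ is unramified, then $\rho_{\pi,\lambda}$ is unramified at $v$ with Frobenius polynomial $P_v$.
\item $H_\tau(\rho_{\pi,\lambda})=H_\tau$ for all $\tau$.
\item If $v\mid\ell$, $\pi_v$ is unramified and $P_v$ is separable, then $\rho_{\pi,\lambda}$ is crystalline at $v$.
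\item If $F$ is imaginary and $\pi^c\cong\pi^\vee$, then $\rho_{\pi,\lambda}$ is odd polarized.
\end{enumerate}
\end{thm}

The references assume that $\pi$ is odd. Here this is automatic. The archimedean parameters of a conjugate self-dual cuspidal representation have the same sign as the representation \cite[Theorem 2.4.10]{Mo15}, and the multiplicity-free parameter at $\tau_0$ admits only the odd sign.

From now on, \emph{automorphic} means isomorphic to some $\rho_{\pi,\lambda}$ as in Theorem \ref{exist}.

\begin{lem}\label{descent}
Let $K/F$ be a tower of cyclic extensions of imaginary CM fields. Let $r$ be an odd polarized representation of $\Gal_F$ whose restriction to $\Gal_K$ is irreducible. Then $r$ is automorphic if and only if $r|_{\Gal_K}$ is.
\end{lem}
\begin{proof}
We may assume that $K/F$ is cyclic of prime degree, with character $\eta$, and we use \cite{AC89}. If $r=\rho_{\pi,\lambda}$, then $\pi\not\cong\pi\otimes\eta$ because $r\not\cong r\otimes\eta$. So the base change of $\pi$ is cuspidal.

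Conversely, if $r|_{\Gal_K}=\rho_{\Pi,\lambda}$, then $\Pi$ is conjugate self-dual and $\Gal(K/F)$-invariant. It descends to a partially regular cuspidal $\pi$ with $\pi^c\cong\pi^\vee\otimes\eta^a$. As $\eta$ comes from a totally even character of $F^+$, the representation $\pi$ is polarizable. Then $r\cong\rho_{\pi,\lambda}\otimes\eta^b$ for some $b$.
\end{proof}

\subsection{Monodromy groups and residual irreducibility}

Let $\pi$ be as in Theorem \ref{exist}, and let $\mathbf G_\lambda$ be the Zariski closure of the image of $\rho_{\pi,\lambda}$. By a theorem of Serre, the connectedness field $L$, cut out by $\Gal_F\to\pi_0(\mathbf G_\lambda)$, does not depend on $\lambda$. Let $L'\subseteq L$ be the connectedness field of $\{\mathrm{ad}\,\rho_{\pi,\lambda}\}$.

\begin{lem}\label{separable}
For all primes $\ell$ split completely in $L'$, apart from a set of density zero, $P_v$ is separable for every $v\mid\ell$. For such $\ell$ and all $\lambda\mid\ell$, the representation $\rho_{\pi,\lambda}$ is crystalline above $\ell$.
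\end{lem}
\begin{proof}
Fix any $\lambda'$. By Sen's theorem the $\tau_0$-Sen operator of $\rho_{\pi,\lambda'}$ lies in the Lie algebra of $\mathbf G_{\lambda'}$, after extension of scalars. It has distinct eigenvalues. So in the identity component of the projective monodromy group, the elements with a repeated eigenvalue form a proper closed subset. The places of $L'$ with Frobenius in this subset have density zero by Chebotarev's theorem. Now apply Theorem \ref{exist}(iii).
\end{proof}

\begin{prop}\label{residual}
There is a set $\mathcal L$ of primes of density one such that, if $\ell\in\mathcal L$ and $\rho_{\pi,\lambda}$ is crystalline above $\ell$, then $\overline\sigma|_{\Gal_{F(\zeta_\ell)}}$ is irreducible for every irreducible constituent $\sigma$ of $\rho_{\pi,\lambda}$.
\end{prop}
\begin{proof}
Compare \cite[Proposition 5.3.2]{BLGGT14}. Fix $v_0$ split in $L$ with $P_{v_0}$ separable, and a number field $E$ containing its roots and the coefficients of all $P_v$. For almost all $\lambda$ the representation $\rho_{\pi,\lambda}$ is defined over $E_\lambda$ \cite[Lemma A.1.5]{BLGGT14}. Restriction of scalars gives a $\Q$-rational compatible system.

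By \cite[Theorem 3.17]{La95}, for a density one set of $\ell$ the simply connected cover of its derived monodromy group has a semisimple model $\mathcal G/\Z_\ell$, and the image of $\Gal_L$ contains that of $\mathcal G(\Z_\ell)$ modulo the centre. So the image of $\Gal_L$ contains that of the commutator subgroup of $\mathcal G(\Z_\ell)$, which surjects onto $\mathcal G(\mathbb F_\ell)$ for $\ell\ge5$. If $\ell$ is large in terms of $n$, an irreducible representation of $\mathcal G$ of dimension at most $n$ has irreducible reduction with restricted highest weight. By Steinberg's theorem this reduction is irreducible under $\mathcal G(\mathbb F_\ell)$.

Thus the irreducible summands of $\sigma|_{\Gal_L}$ have irreducible reductions. For large $\ell$ these are pairwise non-isomorphic, since the roots of $P_{v_0}$ stay distinct modulo $\lambda$. They are permuted transitively by $\Gal_F$, so $\overline\sigma$ is irreducible.

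Suppose that $\overline\sigma$ becomes reducible over $F(\zeta_\ell)$. Then $\overline\sigma\cong\overline\sigma\otimes\overline\varepsilon^{\,a}$ with $\overline\varepsilon^{\,a}$ non-trivial of order at most $n$. We may take $(\ell-1)/n\le a\le(\ell-1)(1-1/n)$. By Fontaine--Laffaille theory, the characters of tame inertia in $\overline\sigma$ at a place above $\ell$ have the form $\vartheta^{-\sum_{i<d}a_i\ell^i}$. Here $\vartheta$ is a fundamental character of some level $d$, and $a_i\in\bigcup_\tau H_\tau$. We obtain a congruence
$$\textstyle\sum_{i<d}(a+a_i'-a_i)\ell^i\equiv0\pmod{\ell^d-1}.$$
For large $\ell$ every digit lies strictly between $0$ and $\ell-1$, which is impossible.
\end{proof}

\subsection{Compact unitary Shimura varieties}\label{shimura}

In the rest of this section and in Section 3, $F$ is imaginary, $F/F^+$ is unramified at all finite places, and the places of $F^+$ above $\ell$ split in $F$. For each split place $v$ we choose $\tilde v\mid v$.

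Fix a partially regular family $(H_\tau)$ of multisets of $N$ integers with $H_{\tau c}=N-1-H_\tau$. Let $e_\tau$ be the number of integers occurring twice in $H_\tau$, and put $l_0=\sum e_\tau$, the sum being over a CM type. We assume that $l_0>0$ and that $l_0$ and $[F^+:\Q]$ are even. There is then a unitary group $G$ over $F^+$ of signatures $(e_\tau,N-e_\tau)$ which is quasi-split at all finite places. It is definite at $\tau_0$, so its Shimura varieties $X_K$ are proper. Let $\cV_\kappa$ be the automorphic vector bundle of highest weight $\kappa$. Its infinitesimal character gives a family of multisets, which we call the Hodge type of $\kappa$.

\begin{thm}[{\cite{Ha90}, \cite{Mo15}, \cite{KMSW14}}]\label{classical}\
\begin{enumerate}[(i)]
\item A Hecke eigensystem in $H^*(X_K,\cV_\kappa)$ comes from an automorphic representation of $G$. Its base change to $\GL_N(\A_F)$ is an isobaric sum of twists of conjugate self-dual cuspidal representations by half-integral powers of $|\det|$. Its weights are given by the Hodge type of $\kappa$.
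\item There is $\kappa_0$ of Hodge type $(H_\tau)$ with the following property. Let $\Pi$ be a tempered conjugate self-dual cuspidal representation of weights $(H_\tau)$, unramified at the inert places. Suppose that $K_v$ is hyperspecial for inert $v$ and that $\Pi_{\tilde v}^{K_v}\ne0$ for split $v$. Then the generalized eigenspace of $\Pi$ in $H^*(X_K,\cV_{\kappa_0})$ is non-zero and lies in at most $l_0+1$ consecutive degrees. The representations contributing to it have component $\Pi_{\tilde v}$ at each split $v$.
\end{enumerate}
\end{thm}

In (ii) the parameter of $\Pi$ is simple and generic, so every member of its packet is automorphic. The degrees are those of the non-degenerate limits of discrete series with a given Harish-Chandra parameter.

If the Hodge type of $\kappa$ is partially regular, Theorem \ref{exist} applies to each summand in (i). The eigensystem therefore has a Galois representation. When this is irreducible, the base change is cuspidal and is compatible with the local components at all split places.

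We work over the ring of integers $\cO$ of a large finite extension of $\Q_\ell$. The variety $X_K$ is a union of components of a Shimura variety of PEL type \cite[\S3]{RSZ20}. Normalizing a Siegel moduli scheme gives proper models $\fX_K/\cO$, with an action of the prime-to-$\ell$ adelic group on the tower. For neat levels, \emph{the maps that change the level away from $\ell$ are finite \'etale on these models}. Let $\cV_\kappa^+\subset\cV_\kappa$ be the $\cO^+$-lattice of \cite{BP21} on the adic generic fibre. Its direct image $\cV_\kappa^\circ$ under specialization is a Hecke-equivariant coherent sheaf on $\fX_K$.

\subsection{Higher Coleman theory}

The group of $\ell$-adic points of $G$ is $\prod_{v\mid\ell}\GL_N(F_{\tilde v})$. Let $T$ be its diagonal torus, $T_0$ the maximal compact subgroup of $T$, and $T^+$ the dominant monoid. Let $\Iw$ be the Iwahori subgroup. Fix a strictly dominant element of $T^+$ and let $U$ be its Hecke operator. Weight space is the space of continuous characters of $T_0$.

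By an \emph{overconvergent complex} we mean one of the complexes $A=\RG_{\cU\cap\cZ}(\cU,\cF)$ of \cite[\S\S5--6]{BP21}. Here $\cU$ is open and $\cZ$ is closed in some $X_K$, and both are preimages under the truncated Hodge--Tate period map. The coefficient $\cF$ is an automorphic vector bundle, a locally projective Banach sheaf of analytic induction, or a bounded complex of these. These sheaves consist of functions on a torsor, and the functions bounded by $1$ give a lattice $\cF^+$. The complex $\RG(X_K,\cV_\kappa)$ is an example.

The Hecke operators at $\ell$ and the comparison maps below are composed of the following \emph{natural maps}: restriction, enlargement of supports, excision, pull-back and trace along a change of level at $\ell$, and bounded maps of coefficients induced by maps of representations. All these data are defined on the whole prime-to-$\ell$ tower and are equivariant for the prime-to-$\ell$ adelic group.

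A power of $U$ is compact on $A$ and factors through the cohomology of a pair of quasi-compact opens. So $A$ has a finite slope part, on which $T$ acts. For a Kostant representative $w$, of length $|w|$, and a small polydisc $Z$ in weight space, let $A_w(Z)$ be the complex defining $\RG_{w,\mathrm{an}}$ in \cite{BP21}. The group $T_0$ acts on it by the universal character. It specializes to a complex $A_w(\nu)$ at each $\nu\in Z$.

\begin{thm}[{\cite[\S\S5--6]{BP21}, for proper Shimura varieties}]\label{coleman}\
\begin{enumerate}[(i)]
\item The finite slope cohomology of $A_w(\nu)$ lies in degree $|w|$. The slopes of $U$ on it are bounded below independently of $\nu$.
\item The complex $\RG(X_{K^\ell\Iw},\cV_\kappa)$ is built from shifts of complexes $A_w(\nu)\otimes\nu^{-1}$ by a finite chain of distinguished triangles and of maps that are isomorphisms on finite slope parts. There is one such complex for each element of the Weyl group, and $\nu$ runs through the orbit, under the dot action, of algebraic characters with the infinitesimal character of $\kappa$. All terms of the chain are overconvergent complexes. All its maps are natural and commute with the Hecke operators at $\ell$.
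\item Given $w$ and a dominant algebraic $\nu$, there is $\kappa$ for which $A_w(\nu)\otimes\nu^{-1}$ occurs in (ii).
\end{enumerate}
\end{thm}

The triangles in (ii) come from the Bruhat filtration and the locally analytic BGG resolution. The other maps change the support, the level or the radius of analyticity.

We also fix the usual notation for refinements. Let $v\mid\ell$. An unramified character $\delta_{\rm sm}$ of $T$ occurring in the Iwahori invariants of a representation orders its Frobenius eigenvalues at $\tilde v$. We write $\varphi(\delta_{\rm sm})$ for the first of them. To a continuous character $\delta$ of $T$ one attaches a character $\delta^\flat$ of $F_{\tilde v}^\times$, which is a coordinate of $\delta$ up to inversion and a fixed twist. It is normalized so that for algebraic $\nu$
\begin{equation}\label{flat}
(\nu\delta_{\rm sm})^\flat=\mathrm{unr}(\varphi(\delta_{\rm sm}))\prod_\tau\tau^{-k_\tau},\qquad k_\tau\in\Z,
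\end{equation}
where, for dominant $\nu$, the integer $k_\tau$ is the smallest $\tau$-Hodge--Tate weight attached to $\nu$.

\section{A lifting theorem in irregular weight}

We write $r\sim r'$ for the relation ``connects to'' between local lifts, as in \cite[\S\S1.3--1.4]{BLGGT14}. It says that the two lifts lie on a common geometric component of the lifting ring, taken potentially crystalline with fixed weights above $\ell$. It is preserved by restriction, direct sums and tensor products, and above $\ell$ it is an equivalence relation. None of this requires distinct weights.

\begin{thm}\label{lifting}
Keep the assumptions of \S\ref{shimura}. Suppose that $\ell>2(N+1)$ and $\zeta_\ell\notin F$. Let $S$ be a finite set of split places of $F^+$ containing those above $\ell$. Let $r_0,r_1:\Gal_F\to\GL_N(\cO)$ be odd polarized, unramified outside $S$ and crystalline of weights $(H_\tau)$, with the same reduction $\overline r$. Assume:
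\begin{enumerate}[(i)]
\item $\overline r|_{\Gal_{F(\zeta_\ell)}}$ is absolutely irreducible;
\item $r_0\sim r_1$ at each place of $S$, and $r_0$ is pure at each place of $S$ prime to $\ell$;
\item $r_0=\rho_{\Pi,\lambda}$ with $\Pi$ tempered and unramified outside $S$;
\item at each place above $\ell$, the representation $\Pi$ is unramified with distinct Satake parameters.
\end{enumerate}
Then $r_1$ is automorphic.
\end{thm}

After adding a place to $S$, choose a neat level $K^\ell$ which is hyperspecial outside $S$ and at which $\Pi$ has invariants. The level $K_\ell$ will be $\Iw$ or $K_\ell^{\rm sph}=\prod_{v\mid\ell}\GL_N(\cO_{F_{\tilde v}})$. Put $K=K^\ell K_\ell$.

\subsection{Taylor--Wiles data}

Let $R^{\rm loc}$ be the completed tensor product of the \emph{unrestricted} lifting rings of $\overline r$ at the places of $S$. The group $\overline r(\Gal_{F(\zeta_\ell)})$ is adequate \cite[Appendix]{Th12}. By \cite[Proposition 4.4]{Th12}, as corrected in \cite[\S7]{Th17}, there is an integer $q$ such that for each $j\ge1$ we can choose:
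\begin{itemize}
\item a set $Q_j$ of $q$ split places $v\notin S$ with $q_v\equiv1\bmod\ell^j$;
\item for $v\in Q_j$, a generalized eigenspace of $\overline r(\Frob_{\tilde v})$, of dimension $d_v$, on which Frobenius is scalar.
\end{itemize}
These have the following property. Let $R_j$ classify the polarized deformations with multiplier $\varepsilon^{1-N}$ that are unramified outside $S\cup Q_j$ and satisfy a condition at each $v\in Q_j$: they are the direct sum of a lift of the chosen eigenspace on which inertia is scalar, and an unramified complement. Then $R_j[[y_1,\dots,y_{N^2|S|}]]$ is a quotient of $R^{\rm loc}[[x_1,\dots,x_g]]$, where
\begin{equation}\label{g}
g=q-[F^+:\Q]N(N-1)/2 .
\end{equation}

For $v\in Q_j$ let $K_{0,v}$ be the parahoric subgroup of type $(N-d_v,d_v)$. Let $\Delta_v$ be the $\ell$-part of the multiplicative group of the residue field. Let $K_{1,v}$ be the kernel of the map $K_{0,v}\to\Delta_v$ given by the determinant of the second block. Put
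$$\mathcal A_v=\cO[X_1^{\pm1},\dots,X_N^{\pm1}]^{S_N},\qquad \mathcal B_v=\cO[X_1^{\pm1},\dots,X_N^{\pm1}]^{S_{N-d_v}\times S_{d_v}},\qquad \mathrm{Res}_v=\prod_{a\le N-d_v<b}(X_a-X_b).$$
The algebra $\mathcal A_v$ is the spherical Hecke algebra. Bernstein's construction maps $\mathcal B_v[\Delta_v]$ to the Hecke algebra of $K_{1,v}$, compatibly with the Jacquet functor (compare \cite{Th22}).

\begin{lem}\label{parahoric}
Let $M$ be a smooth representation of $\GL_N(F_{\tilde v})$ over $\cO/\ell^j$. Then $M^{K_v}\otimes_{\mathcal A_v}\mathcal B_v\to M^{K_{0,v}}$ is an isomorphism after inverting $\mathrm{Res}_v$.
\end{lem}
\begin{proof}
As $q_v=1$ in $\cO/\ell^j$, the Iwahori--Hecke algebra is $(\cO/\ell^j)[X_i^{\pm1}]\rtimes S_N$. Since $\ell>N$, the invariants under $K_v$ and $K_{0,v}$ are the invariants of $S_N$ and $S_{N-d_v}\times S_{d_v}$ in the Iwahori invariants. Regard the Iwahori invariants as an $S_N$-equivariant sheaf on the torus. Where $\mathrm{Res}_v$ is invertible, all stabilizers lie in $S_{N-d_v}\times S_{d_v}$. After strict henselization at such a point, both sides are the invariants of the stalk under the stabilizer.
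\end{proof}

Let $\T_j$ be the tensor product of the spherical Hecke algebras at the split places outside $S\cup Q_j$ and of the $\mathcal B_v[\Delta_v]$ for $v\in Q_j$. Frobenius polynomials and the inertial characters at $Q_j$ define a map $\T_j\to R_j$ with dense image. Let $\fm_j$ be the corresponding maximal ideal. Let $K_1(Q_j)\subset K_0(Q_j)\subset K$ be the evident levels, and $\Delta_j=\prod\Delta_v$. Put
$$C_j(\kappa,K_\ell)=\RG(\fX_{K_1(Q_j)},\cV_\kappa^\circ)_{\fm_j}.$$
This is a perfect complex over $\cO[\Delta_j]$, because $\fX_{K_1(Q_j)}\to\fX_{K_0(Q_j)}$ is an \'etale $\Delta_j$-torsor of proper schemes. By Lemma \ref{parahoric}, for large $j$ its reduction modulo $\ell^j$ and the augmentation ideal is the localization of $\RG(\fX_K,\cV_\kappa^\circ/\ell^j)$ at $\overline r$.

If $\kappa$ has regular Hodge type, every eigensystem in $C_j[1/\ell]$ factors through $R_j$. Indeed its base change is regular and cuspidal. At $v\in Q_j$, the Jacquet module contains a product of a spherical representation and a twist of one. Their parameters are disjoint modulo $\lambda$, and hence not linked. So the local component is induced from this product, and local-global compatibility gives the condition at $v$.

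Fix a non-principal ultrafilter $\mathfrak F$ on the indices $j$, and surjections from $S_\infty=\cO[[s_1,\dots,s_q]]$ to $\cO[\Delta_j]$ sending the $1+s_i$ to generators. Patching along $\mathfrak F$ gives a ring $R_\infty$ and perfect complexes $C_\infty(\kappa,K_\ell)$ over $S_\infty$. The ring $R_\infty[[y_i]]$ is a quotient of $R^{\rm loc}[[x_i]]$. The ring $\T=\prod_j\T_j$ acts on the complexes and surjects onto $R_\infty$. Let $\fm\subset\T$ be the preimage of the maximal ideal. A $\overline\Q_\ell$-point $y$ of $R_\infty$ gives a representation $r_{y,v}$ of $\Gal_{F_{\tilde v}}$ for each $v\in S$. \emph{We do not assume that $\T$ acts through $R_\infty$.}

\subsection{Patching overconvergent complexes}

Let $A=\RG_{\cU\cap\cZ}(\cU,\cF)$ be an overconvergent complex. Put $\Lambda=S_\infty$ if the weight is fixed. If $A=A_w(Z)$, put $\Lambda=S_\infty[[z]]$, where $z$ denotes coordinates on $Z$. For an open ideal $J\subset\Lambda$ and large $j$, the ring $\Lambda/J$ is a $\Delta_j$-module. We can therefore twist $\cF^+\otimes\Lambda/J$ by the $\Delta_j$-torsor to get a sheaf $\cF^+_{j,J}$ at level $K_0(Q_j)$. (In a family, the tensor product is over $\cO\langle z\rangle$.) Define
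$$P(A)=R\varprojlim_J\ \prod_{\mathfrak F}\ \RG_{\cU\cap\cZ}\big(\cU_{K_0(Q_j)},\cF^+_{j,J}\big)\Big[\prod_{v\in Q_j}\mathrm{Res}_v^{-1}\Big],$$
where $\prod_{\mathfrak F}$ is the ultraproduct.

This makes sense for the following reason. The prime-to-$\ell$ covers are finite \'etale on integral models, so $\cF^+$ satisfies Galois descent along them without higher cohomology. The displayed cohomology is thus the derived functor of taking invariant sections with support, applied to a smooth equivariant sheaf on the tower of levels outside $S$. In particular it is a complex of Hecke modules.

By the same description, a natural map induces a $\T$-equivariant map of patched complexes, after multiplication by a power of $\ell$ independent of $j$. Distinguished triangles and commutation relations between natural maps are preserved.

The cohomological dimension of our spaces is bounded, so $P(A)$ commutes with specialization of $\Lambda$. It is derived complete with bounded reduction modulo the maximal ideal. Hence it is represented by a bounded complex of completed free $\Lambda$-modules. For an affinoid algebra $B$ over the open polydisc with coordinates $s,z$, completed base change gives a bounded complex $P(A)_B$ of orthonormalizable Banach $B$-modules.

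We record two comparisons. Both use the fact that $H^i(Y,\cO^+)$ is killed by a power of $\ell$ when $Y$ is a smooth affinoid and $i>0$ \cite{Ba82}.

First, the higher direct images of $\cV_\kappa^+$ under specialization are killed by a power of $\ell$. By the projection formula, the same power works at every smaller prime-to-$\ell$ level. So the maps $\RG(\fX,\cV_\kappa^\circ)\to\RG(X,\cV_\kappa^+)$ have inverses up to a power of $\ell$ independent of $j$. Consequently $C_\infty(\kappa,K_\ell)[1/\ell]$ is the summand at $\fm$ of the patched classical complex. Moreover $T^+$ acts on $C_\infty(\kappa,\Iw)[1/\ell]$, by limits of operators on the $C_j$ with bounded denominators.

Second, consider the $\ell$-adic completion of $\RG_{\cU\cap\cZ}(\cU,\cF^+)$ at the base level. For a pair of quasi-compact opens it computes $A$ after inverting $\ell$. In general a power of $U$ factors through such a pair. So for $\alpha\ne0$, the cones of $(U-\alpha)^e$ on the completed complex and on $A$ agree after inverting $\ell$. (We clear denominators to form the integral cone.) The cohomology of the integral cone is derived complete and of finite rank, so it is an extension of a finite free $\cO$-module by a module killed by a power of $\ell$. By Lemma \ref{parahoric}, passing to the fibre $P(A)_0$ at the origin amounts to tensoring with the finite free $\mathcal A_v$-algebras $\mathcal B_v$, localizing, and taking a limit. We conclude:
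\begin{equation}\label{origin}
\begin{gathered}
H^i\big(\mathrm{cone}((U-\alpha)^e\mid P(A)_0)\big)\ \text{ is a direct summand of }\ H^i\big(\mathrm{cone}((U-\alpha)^e\mid A)\big)^{\oplus b},\\
\text{where $b$ depends only on $N$ and $q$.}
\end{gathered}
\end{equation}

The operator $U$ need not be compact on $P(A)_B$. The next lemma replaces compactness.

\begin{lem}\label{riesz}
Let $\alpha\ne0$. There are a closed polydisc $\mathrm{Sp}\,B$ around the origin, a closed disc $D$ around $\alpha$, and a perfect complex $P^\alpha$ of $B$-modules with the following properties.
\begin{enumerate}[(i)]
\item $H^i(P^\alpha)$ is a direct summand of $H^i(P(A)_B)$, stable under every $B$-linear operator commuting with $U$. The same holds, compatibly, in each fibre.
\item For $x\in\mathrm{Sp}\,B$ and $\beta\in D$, the operator $U-\beta$ is bijective on the complement of $H^i(P^\alpha_x)$ in $H^i(P(A)_x)$.
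\item $U-\alpha$ is nilpotent on $H^i(P_0^\alpha)$. This group vanishes unless $\alpha$ is an eigenvalue of $U$ on $H^i(A)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P^\alpha$ be the cone of $U-X$ on the base change of $P(A)$ to $\mathrm{Sp}\,B\times D$, where $X$ is the coordinate on $D$. By \eqref{origin}, its fibre at $(0,\alpha)$ has finite-dimensional cohomology. That fibre is a bounded complex of Banach spaces over a discretely valued field, so it retracts onto its cohomology by a continuous homotopy. If $\mathrm{Sp}\,B$ and $D$ are small, the differential of $P^\alpha$ differs from that of the fibre by an operator of small norm. The series in the homological perturbation lemma then converge. Hence $P^\alpha$ is perfect over $\mathrm{Sp}\,B\times D$.

The dimensions in \eqref{origin} are bounded as $e\to\infty$, because a power of $U$ is compact on $A$. So the support of $P^\alpha$ meets $\{0\}\times D$ in a finite set. Shrink $D$ so that this set is contained in $\{\alpha\}$, and then shrink $\mathrm{Sp}\,B$. Weierstrass preparation gives a monic $Q\in B[X]$ which kills $P^\alpha$, equals a power of $X-\alpha$ at the origin, and satisfies
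$$\cO(\mathrm{Sp}\,B\times D)/(Q)=B[X]/(Q).$$
In particular $P^\alpha$ is perfect over $B$.

The natural map $P(A)_B\to P^\alpha$ intertwines $U$ and $X$. By the displayed equality it induces an isomorphism on the cones of $Q$. So $Q(U)$ is invertible on the fibre of this map, and $H^i(P^\alpha)$ is identified with the $Q(U)$-primary part of $H^i(P(A)_B)$. The same argument works over each $x\in\mathrm{Sp}\,B$, and there also with $X-\beta$ in place of $Q$. This gives (i) and (ii).

Finally, the groups in \eqref{origin} form compatible systems as $e$ varies. Passing to the limit, which removes the contribution of the neighbouring degree, gives (iii).
\end{proof}

The lemma applies equally to the cone of a natural map commuting with $U$. By (ii), for $(s,\beta)$ near $(0,\alpha)$, taking generalized $\beta$-eigenspaces in the fibres at $s$ preserves long exact sequences. By (iii), if $\alpha$ is not an eigenvalue on $H^*(A)$, then these eigenspaces vanish for $(s,\beta)$ near $(0,\alpha)$. We shall apply this to the finitely many terms of the chain in Theorem \ref{coleman}(ii).

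\subsection{Crystalline periods}

Fix $v\mid\ell$. An eigensystem $y$ of $\T[T^+]$ in a fibre of $C_\infty(\kappa,\Iw)[1/\ell]$ lies over a point $s(y)$ of the open polydisc. It gives an unramified character of $T$, and hence a number $\varphi(y)$. Frobenius on $D_{\rm st}$ and $D_{\rm cris}$ means the linearized Frobenius.

\begin{lem}\label{regular}
Suppose that $\kappa$ has regular Hodge type and that the generalized eigenspace of $y$ has non-zero Euler characteristic. Then $y|_\T$ factors through $R_\infty$. Moreover $r_{y,v}$ is semistable with the Hodge type of $\kappa$, and $\varphi(y)$ is an eigenvalue of Frobenius on $D_{\rm st}(r_{y,v})$.
\end{lem}
\begin{proof}
By \cite{Ki08}, the semistable lifts of a given Hodge type are parametrized by a quotient of the lifting ring. The coefficients of the Frobenius polynomial lie in that quotient, with $\ell$ inverted. So the points satisfying the conclusion form the zero set of an ideal $\mathfrak a\subset\T[T^+]$.

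Let $a=(a_j)\in\mathfrak a$, and let $\chi$ be a character of finite order of $\Z_\ell^q$, viewed as a point of $S_\infty$. The alternating trace of $a$ on $C_\infty\otimes\chi$ is the limit along $\mathfrak F$ of the alternating traces of $a_j$ on $C_j\otimes\chi$. These complexes have cohomology of bounded dimension after inverting $\ell$. Their eigensystems come from regular cuspidal representations with Iwahori-fixed vectors above $\ell$. By local-global compatibility \cite[Theorem 2.1.1]{BLGGT14}, they satisfy the conclusion of the lemma with $R_j$ in place of $R_\infty$. Their limits therefore kill $\mathfrak a$, and the trace is zero.

The points $\chi$ are Zariski dense in $\mathrm{Spec}\,S_\infty[1/\ell]$. So every element of $\mathfrak a$ has trace zero on $C_\infty[1/\ell]$. Complete at $s(y)$ and let $e_y$ be the idempotent of $y$. As $\mathfrak a$ is an ideal, $ae_y$ has trace zero. In the fibre this says that $y(a)$ times the Euler characteristic is zero. Hence $y(a)=0$.
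\end{proof}

\begin{prop}\label{period}
Let $\kappa$ be arbitrary, and let $y$ be an eigensystem in a fibre of $C_\infty(\kappa,\Iw)[1/\ell]$. If $s(y)$ is sufficiently close to $0$, then $y|_\T$ factors through $R_\infty$, the Sen weights of $r_{y,v}$ are given by the Hodge type of $\kappa$, and $\varphi(y)$ is an eigenvalue of Frobenius on $D_{\rm cris}(r_{y,v})$.
\end{prop}
\begin{proof}
We first construct a family in which the weight varies. Fix $w$, an algebraic character $\nu$, and $\alpha\ne0$. Apply Lemma \ref{riesz} to $A_w(Z)$, with $Z$ centred at $\nu$. By Theorem \ref{coleman}(i), after shrinking $\mathrm{Sp}\,B$ the complex $P^\alpha$ is a finite projective $B$-module $M$ in degree $|w|$.

Let $\cE$ be the reduced affinoid space of the $B$-algebra generated by $\T$ and $T$ in $\mathrm{End}_B(M)$. Each irreducible component of $\cE$ is finite and surjective over $\mathrm{Sp}\,B$. The ring $\T$ acts on the integral complex, so it maps to power-bounded functions. Shrink again, so that each connected component of $\cE$ lies in one residue class of the previous $\cE$. The points lying over $\fm$ then form a union of connected components, and we discard the others. Write $\delta_x$ for the character of $T$ at $x\in\cE$, and $\mathcal R$ for the Robba ring.

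We claim that for every $x\in\cE$:
\begin{enumerate}[(a)]
\item $x|_\T$ factors through $R_\infty$;
\item the Sen weights of $r_{x,v}$ are those attached to the weight $\delta_x|_{T_0}$;
\item there is a non-zero map of $(\varphi,\Gamma)$-modules $\mathcal R(\delta_x^\flat)\to D_{\rm rig}(r_{x,v})$.
\end{enumerate}

Let $\nu'$ be a sufficiently dominant algebraic weight with $(0,\nu')\in\mathrm{Sp}\,B$. Take $\kappa'$ as in Theorem \ref{coleman}(iii) for $(w,\nu')$. The slopes of $U$ on $\cE$ are bounded. Passing from $\nu'$ to another element of its dot orbit lowers the slope by an amount that grows with the dominance of $\nu'$. By the slope bound in Theorem \ref{coleman}(i), the eigenvalues of $U$ on $M_{(0,\nu')}\otimes\nu'^{-1}$ therefore occur in none of the other complexes $A_{w''}(\nu'')\otimes\nu''^{-1}$ of the chain for $\kappa'$.

Apply Lemma \ref{riesz} to that chain at these eigenvalues. Let $s$ lie in a small neighbourhood of $0$, depending on $\nu'$, and let $x$ lie over $(s,\nu')$. Then the twist of $x$ by $\nu'^{-1}$ occurs in the fibre of $C_\infty(\kappa',\Iw)$ in exactly one degree. Lemma \ref{regular} gives (a) and (b) for $x$, together with a Frobenius eigenvector in $D_{\rm st}(r_{x,v})$.

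By \eqref{flat}, the slope of this eigenvector exceeds the smallest Hodge slope by a bounded amount. If the monodromy operator did not kill it, it would generate a submodule of rank at least two whose slopes are no larger. For $\nu'$ sufficiently dominant this contradicts weak admissibility. So the eigenvector is crystalline. As the $k_\tau$ in \eqref{flat} are the smallest weights, it gives (c).

The points just considered are Zariski dense in $\cE$. Hence $\T\to\cO(\cE)$ factors through $R_\infty$, which is (a). The resulting map is continuous, since its image is power-bounded and the maximal ideal goes to topologically nilpotent elements. So we have a family of local representations on $\cE$. Its Sen polynomial is analytic, which gives (b). Condition (c) is Zariski closed, because the $(\varphi,\Gamma)$-cohomology of a family is a perfect complex compatible with base change \cite[\S4.4]{KPX14}. This proves the claim.

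Now return to $y$. As $s(y)\to0$, its $U$-eigenvalue approaches one of the finitely many eigenvalues in the fibre at $0$, and these are non-zero. Apply Lemma \ref{riesz} to the chain for $\kappa$ at these eigenvalues. It shows that for some $(w,\nu)$ in the chain, the twist of $y$ by $\nu$ occurs in the fibre of $P(A_w(\nu))$ at $s(y)$. So this twist is a point of one of finitely many spaces $\cE$ as above. Assertions (a) and (b) give the first two conclusions. By \eqref{flat}, the module of rank one in (c) is crystalline with Frobenius eigenvalue $\varphi(y)$. A non-zero map out of it is injective, which gives the third conclusion.
\end{proof}

\subsection{Proof of Theorem \ref{lifting}}

Let $C=C_\infty(\kappa_0,K_\ell^{\rm sph})[1/\ell]$. Let $\mathbf T$ be the image of $\T[1/\ell]$ in the endomorphisms of $H^*(C)$. It is finite over $S_\infty[1/\ell]$, and its closed points are the eigensystems in the fibres of $C$. The representations $r_0,r_1$ define points $\xi_0,\xi_1$ of $R_\infty$ over $s=0$. By Theorem \ref{classical}(ii), $\xi_0$ is a point of $\mathbf T$.

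We first show that the points of $\mathbf T$ near $\xi_0$ are crystalline. By hypothesis (iv), $\Pi_\ell^{\Iw}$ is a direct sum of distinct characters $\delta$ of $T$, one for each choice of orderings of the Satake parameters. The spherical vector generates it under $T$, so it has a non-zero component in each. Over a small polydisc we can split off the summand of $C$ at $\xi_0$ and the summand of $C_\infty(\kappa_0,\Iw)[1/\ell]$ at $(\xi_0,\delta)$. The natural map between them is a quasi-isomorphism at $s=0$, and hence near $s=0$.

Thus a point $y$ of $\mathbf T$ near $\xi_0$ extends, for every $\delta$, to an eigensystem of Iwahori level near $(\xi_0,\delta)$. By Proposition \ref{period}, $y$ factors through $R_\infty$. Moreover, for each $v\mid\ell$, Frobenius on $D_{\rm cris}(r_{y,v})$ has an eigenvalue close to each of the $N$ distinct numbers $\varphi(\delta)$. Therefore $r_{y,v}$ is crystalline, with weights $(H_\tau)$.

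By Theorem \ref{classical}(ii) and \cite[Lemma 6.2]{CG18}, some irreducible component $Y$ of $\mathrm{Spec}\,\mathbf T$ through $\xi_0$ has dimension at least $q-l_0$. Its points near $\xi_0$ are Zariski dense in it. So $Y$ is a closed subset of the crystalline locus of $\mathrm{Spec}\,R_\infty[1/\ell]$. Adjoining the variables $y_i$ gives an irreducible closed subset
$$Y^\square\subseteq\mathcal X=\mathrm{Spec}\,R^{\rm loc,cr}[[x_1,\dots,x_g]][1/\ell],\qquad \dim Y^\square\ge q-l_0+N^2|S|.$$
Here $R^{\rm loc,cr}$ is the quotient of $R^{\rm loc}$ that is crystalline of weights $(H_\tau)$.

The generic fibre of the local ring at $v\nmid\ell$ has dimension $N^2$. At $v\mid\ell$, each embedding $\tau$ adds the dimension $N(N-1)/2-e_\tau$ of the corresponding flag variety \cite{Ki08}. By \eqref{g}, we get $\dim\mathcal X=q-l_0+N^2|S|$. So $Y^\square$ is an irreducible component of $\mathcal X$.

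The point $\xi_0$ is a regular point of $\mathcal X$, by \cite{Ki08} above $\ell$ and by purity elsewhere \cite[Lemma 1.3.2]{BLGGT14}. Hence $Y^\square$ is the only component through it. By hypothesis (ii), $Y^\square$ contains $\xi_1$. Thus $\xi_1$ occurs in the fibre of $C$ at $s=0$, so the eigensystem of $r_1$ occurs in $H^*(X_K,\cV_{\kappa_0})$. Since $r_1$ is irreducible, it is automorphic by the remarks after Theorem \ref{classical}. \qed

\section{Potential automorphy}

In this section $F$ is any imaginary CM field with $\zeta_\ell\notin F$. Call an $m$-dimensional representation $\sigma$ of $\Gal_F$ \emph{admissible} if:
\begin{itemize}
\item it is odd polarized and unramified almost everywhere;
\item it is potentially diagonalizable above $\ell$, with partially regular weights;
\item $\ell>2(m^2+1)$ and $\overline\sigma|_{\Gal_{F(\zeta_\ell)}}$ is irreducible.
\end{itemize}

\begin{prop}\label{tensor}
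Let $\sigma$ be admissible. Suppose that $\overline\sigma$ is the reduction of the Galois representation of an ordinary regular algebraic conjugate self-dual cuspidal representation. Then $\sigma$ is automorphic.
\end{prop}
\begin{proof}
If $\sigma$ is regular this is \cite[Theorem 4.2.1]{BLGGT14}, so we assume that it is not. By Lemma \ref{descent} we may make solvable CM base changes linearly disjoint from the field cut out by $\overline\sigma\oplus\overline\varepsilon$. We may thus assume that there is a finite set $S$ of split places, containing the ramified ones and those above $\ell$, at which $\overline\sigma$ and $\overline\varepsilon$ are trivial. We may also assume that for $v\mid\ell$
$$\sigma|_{\Gal_{F_{\tilde v}}}\sim\chi_{v,1}\oplus\dots\oplus\chi_{v,m}$$
with crystalline characters $\chi_{v,i}$. Fix an integer $b$ larger than the difference of any two Hodge--Tate weights of $\sigma$. By \cite[Theorem 4.4.1]{BLGGT14} there is a regular automorphic odd polarized lift $\sigma'$ of $\overline\sigma$, unramified outside $S$, with the following local behaviour. At $\tilde v\mid\ell$ it connects to $\bigoplus_{i=1}^m\varepsilon^{-bi}$, and at the other places of $S$ it connects to $\sigma$.

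\emph{Step 1: auxiliary characters.} Choose a split place $u\notin S$ of odd residue characteristic. Choose a rational prime $p$, prime to $S$ and $u$, which splits completely in $F$. By the Grunwald--Wang theorem there is a totally real cyclic extension $M^+/F^+$ of degree $m$ such that:
\begin{itemize}
\item the places of $S\cup\{u\}$ split completely;
\item one place above $p$ is totally ramified, and the others are unramified.
\end{itemize}
Put $M=M^+F$. It is linearly disjoint over $F$ from the field cut out by $\overline\sigma\oplus\overline\varepsilon$. Write $\tilde v_1,\dots,\tilde v_m$ for the places of $M$ above $\tilde v$.

By \cite[Lemma A.2.5]{BLGGT14} there are algebraic characters $\theta,\theta'$ of $\Gal_M$ with the same reduction such that:
\begin{itemize}
\item $\theta\theta^c=\theta'\theta'^c=\varepsilon^{m-m^2}$;
\item on inertia at $\tilde v_i\mid\ell$ we have $\theta=\chi_{v,i}$ and $\theta'=\varepsilon^{-bi}$;
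\item $\overline\theta$ is ramified at exactly one place above $\tilde u$.
\end{itemize}
Define
$$r_0=\sigma'\otimes\Ind_M^F\theta,\qquad r_1=\sigma\otimes\Ind_M^F\theta'.$$
These are odd polarized of dimension $N=m^2$, with the same reduction. This reduction is irreducible over $F(\zeta_\ell)$, because the conjugates of $\overline\sigma\otimes\overline\theta$ are irreducible over $M(\zeta_\ell)$ and are distinguished by their ramification above $\tilde u$. For $\tau$ inducing $\tilde v$, both representations have weights $H_\tau(\sigma)+\{b,2b,\dots,mb\}$. These weights are partially regular.

The representation $r_0$ is induced from a regular automorphic representation of $\Gal_M$. By cyclic automorphic induction \cite{AC89} it equals $\rho_{\Pi,\lambda}$ for a cuspidal $\Pi$. By \cite[Theorem 2.1.1]{BLGGT14}, $r_0$ is pure and $\Pi$ is tempered.

\emph{Step 2: no ratio of two crystalline Frobenius eigenvalues of $r_0$ at $\tilde v\mid\ell$ is a root of unity.} The eigenvalues are the products $a_k\theta(\tilde v_i)$. Here the $a_k$ are the eigenvalues for $\sigma'$, and $\theta(\tilde v_i)$ is the value of the Hecke character attached to $\theta$. The representation $\sigma'$ connects to an ordinary one, so it is ordinary and $a_k$ has the valuation of $q_v^{bk}$. By the choice of $b$, products with different $k$ have different valuations.

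It remains to compare $\theta(\tilde v_i)$ with $\theta(\gamma^{-1}\tilde v_i)$ for $1\ne\gamma\in\Gal(M/F)$. Let $h_\tau$ be the weights of $\theta$, and let $\Sigma$ be the set of embeddings of $M$ inducing $\tilde v_i$. Suppose that the ratio is a root of unity. Taking valuations of all its conjugates gives
\begin{equation}\label{slopes}
\sum_{\tau\in\Sigma}(h_{t\tau}-h_{t\tau\gamma})=0\qquad\text{for all }t\in\Gal_\Q .
\end{equation}
The elements of $\Sigma$ have distinct restrictions to $F^+$. Choose $t$ so that some $\tau_1\in t\Sigma$ lies above an embedding $\tau_0$ at which $\sigma$ is regular. By the ramification at $p$, a suitable inertia group above $p$ contains an element $t'$ with $t'\tau_1=\tau_1\gamma$ which fixes every embedding of $M$ not above $\tau_0|_{F^+}$. Applying \eqref{slopes} to the elements $t'^at$ shows that $h_{\tau_1\gamma^a}-h_{\tau_1\gamma^{a+1}}$ does not depend on $a$. Its sum over a period is zero, so $h_{\tau_1}=h_{\tau_1\gamma}$. But the $h_\tau$ for $\tau$ above $\tau_0$ form a translate of $H_{\tau_0}(\sigma)$, so they are distinct. This is a contradiction.

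\emph{Step 3: lifting and descent.} Make a solvable CM base change $F'/F$ of even degree, linearly disjoint from the compositum of $M$ and the field cut out by $\overline\sigma\oplus\Ind\,\overline\theta\oplus\overline\varepsilon$. We can arrange that $F'/F'^+$ and $MF'/F'$ are unramified at all finite places. We can also arrange that $\theta,\theta'$ become unramified away from $\ell$ and residually trivial above $\ell$, and that $\Pi$ becomes unramified above $\ell$.

Above $\ell$, both $r_0$ and $r_1$ now connect to $\bigoplus_{i,k}\chi_{v,i}\varepsilon^{-bk}$. At the other places above $S$ we have $\sigma'\sim\sigma$. There also $\Ind\,\theta\sim\Ind\,\theta'$, since both are unramified. By Step 2 the Satake parameters above $\ell$ are distinct. Theorem \ref{lifting} therefore applies, and $r_1|_{\Gal_{F'}}=\rho_{\Pi_1,\lambda}$ for a cuspidal $\Pi_1$.

The representation $\Pi_1$ is invariant under twisting by the characters of $\Gal(MF'/F')$. So it is induced from a unitary cuspidal representation $\Pi'$ of $\GL_m(\A_{MF'})$. The conjugates of $\Pi'$ under $\Gal(MF'/F')$ have disjoint infinitesimal characters above $\tau_0$. One of them is $(\Pi'^c)^\vee$, which has the same infinitesimal character as $\Pi'$ by Clozel's purity lemma. Hence $\Pi'$ is conjugate self-dual, and Theorem \ref{exist} applies to it. Up to a Tate twist, its Galois representation is $\sigma|_{\Gal_{MF'}}$ tensored with a conjugate of $\theta'$. So $\sigma|_{\Gal_{MF'}}$ is automorphic, and Lemma \ref{descent} finishes the proof.
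\end{proof}

\begin{prop}\label{potential}
Let $\sigma_1,\dots,\sigma_k$ be admissible. There is a finite Galois CM extension $F_1/F$ with the following property. For every intermediate field $F'$ with $\Gal(F_1/F')$ solvable, each $\sigma_i|_{\Gal_{F'}}$ is irreducible and automorphic.
\end{prop}
\begin{proof}
By \cite[Proposition 3.3.1]{BLGGT14}, all the $\overline\sigma_i$ become ordinarily automorphic over one Galois CM extension $F_1$. We can take $F_1$ linearly disjoint from the field cut out by $\overline\varepsilon\oplus\bigoplus\overline\sigma_i$. Apply Proposition \ref{tensor} over $F_1$, and then Lemma \ref{descent}.
\end{proof}

\section{Proofs of the main theorems}

We write $\rho_\lambda$ for $\rho_{\pi,\lambda}$. The polarization attaches to each irreducible constituent $\sigma$ of $\rho_\lambda$ a constituent $\sigma^\dagger$, which is a twist of $(\sigma^c)^\vee$. It satisfies $H_{\tau_0}(\sigma^\dagger)=\omega-H_{\tau_0c}(\sigma)$. Since $H_{\tau_0}$ has no repetition, the constituents have multiplicity one and disjoint sets of $\tau_0$-weights. So $\sigma$ is Hodge symmetric if and only if $\sigma\cong\sigma^\dagger$.

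\subsection{Proof of Theorem \ref{criterion}}

If $F$ is totally real, choose a CM quadratic extension not contained in $L$ over which $\pi$ stays cuspidal. Restriction to it does not change the monodromy groups. After twisting and discarding finitely many primes, we may thus assume that $F$ is imaginary and $\pi^c\cong\pi^\vee$.

Take $\mathcal L$ from Proposition \ref{residual}. Remove the primes that ramify in $F$ and those that are small compared with $n$ and the weights. Let $\ell\in\mathcal L$, and suppose that $\rho_\lambda=\sigma_1\oplus\dots\oplus\sigma_k$ is crystalline with Hodge symmetric irreducible constituents.

As $\sigma_i\cong\sigma_i^\dagger$ has multiplicity one, the pairing of Theorem \ref{exist}(iv) is non-degenerate on it. So $\sigma_i$ is odd polarized. It lies in the Fontaine--Laffaille range, so it is potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT14}. By Proposition \ref{residual} it is admissible.

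Let $F_1$ be given by Proposition \ref{potential}. Brauer's theorem gives $1=\sum_an_a\Ind_{F_a}^F\chi_a$, where $\Gal(F_1/F_a)$ is solvable and $\chi_a$ is a character of it. Write $\sigma_i|_{\Gal_{F_a}}=\rho_{\pi_{i,a},\lambda}$. Each $\pi_{i,a}$ is conjugate self-dual, and hence unitary. For a large finite set $S$,
$$L^S(s,\pi\times\pi^\vee)=\prod_{i,i'}\prod_aL^S\big(s,(\pi_{i,a}\otimes\chi_a)\times\pi_{i',a}^\vee\big)^{n_a}.$$
By \cite{JS81,Sh81}, the left side has a simple pole at $s=1$, while the right side has a pole of order
$$\sum_{i,i'}\sum_an_a\dim\mathrm{Hom}_{\Gal_{F_a}}(\sigma_{i'},\sigma_i\otimes\chi_a)=\sum_{i,i'}\dim\mathrm{Hom}_{\Gal_F}(\sigma_{i'},\sigma_i)=k .$$
Hence $k=1$. \qed

\subsection{Proof of Theorem \ref{real}}

\begin{lem}\label{symmetric}
Under hypothesis (i) of Theorem \ref{main} or hypothesis (a) of Theorem \ref{real}, every irreducible constituent of every $\rho_\lambda$ is Hodge symmetric.
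\end{lem}
\begin{proof}
Suppose that $\sigma\not\cong\sigma^\dagger$, and let $k=\dim\sigma$. The sets $I=H_{\tau_0}(\sigma)$ and $J=H_{\tau_0}(\sigma^\dagger)$ are disjoint, and $J=\omega-I$ if $F$ is totally real. The character $\det\sigma$ has integral Sen weights, so it comes from an algebraic Hecke character. Its weight is
$$\omega'=\sum_{h\in H_{\tau_0}(\sigma)}h+\sum_{h\in H_{\tau_0c}(\sigma)}h=k\omega+\sum_{h\in I}h-\sum_{h\in J}h .$$
Its value at an unramified $\Frob_v$ has absolute value $q_v^{\omega'/2}$ and is a product of $k$ roots of $P_v$. By \eqref{JS} we get $|\omega'-k\omega|<k$. This contradicts \eqref{gap}.
\end{proof}

Case (a) now follows from Lemma \ref{separable} and Theorem \ref{criterion}.

In case (b) we use the argument of \cite{PT15}. Let $u$ be the given tempered place. Let $E\subset\overline\Q$ be a Galois number field containing $L'$, the roots of $P_u$ and the coefficients of all $P_v$. Consider the $\lambda$, prime to $u$ and unramified in $E$, whose Frobenius in $\Gal(E/\Q)$ is complex conjugation. They lie above a set of primes of positive density. These primes split completely in the totally real field $L'$. By Lemma \ref{separable} we may therefore assume that $\rho_\lambda$ is crystalline, and also that $\ell\in\mathcal L$.

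Let $\gamma\in\Gal(\overline\Q_\ell/\Q_\ell)$ lift Frobenius, and let it act on coefficients. The roots of $\overline{P_v}$ are the numbers $q_v^\omega/\alpha$, so ${}^\gamma\rho_\lambda\cong\rho_\lambda^\vee\otimes\varepsilon^{-\omega}$. For a constituent $\sigma$ of $\rho_\lambda$, both ${}^\gamma\sigma$ and $\sigma^\vee\otimes\varepsilon^{-\omega}$ are constituents of this representation. By temperedness they have the same eigenvalues at $\Frob_u$. As $P_u$ is separable, they are isomorphic. Since $\gamma\tau_0=\tau_0$, it follows that $H_{\tau_0}(\sigma)=\omega-H_{\tau_0}(\sigma)$. Theorem \ref{criterion} now applies. \qed

\subsection{Proof of Theorem \ref{main}}

Hypothesis (i) with $k=1$ shows that $\pi$ is partially regular. By Lemmas \ref{separable} and \ref{symmetric} and Theorem \ref{criterion}, $\rho_{\lambda_0}$ is irreducible for some $\lambda_0$. Let $V$ be its underlying space.

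Suppose that some $\rho_\lambda$ has a subrepresentation $\sigma$ of dimension $k$ with $0<k<n$. As before, $\det\sigma$ comes from an algebraic Hecke character. Let $\psi$ be its $\lambda_0$-adic realization. For almost all $v$, the number $\psi(\Frob_v)$ is a product of $k$ roots of $P_v$. Let $\mathbf H$ be the monodromy group of $\rho_{\lambda_0}\oplus\psi$. By Chebotarev's theorem, $\psi(h)$ is an eigenvalue of $h$ on $\wedge^kV$ for every $h\in\mathbf H$.

After extending scalars, choose a maximal torus $\mathbf S\subset\mathbf H$ whose Lie algebra contains the $\tau_0$-Sen operator. Its weights $\mu_1,\dots,\mu_n$ on $V$ are distinct, and they correspond to the elements of $H_{\tau_0}$. We have $\psi|_{\mathbf S}=\sum_{i\in I}\mu_i$ for some set $I$ of cardinality $k$. By (i), distinct subsets of $H_{\tau_0}$ of the same cardinality have distinct sums, so $I$ is unique. The normalizer $N_{\mathbf H}(\mathbf S)$ fixes $\psi$. It therefore preserves $I$, and the sum $V_I$ of the corresponding weight spaces.

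Let $\alpha$ be a root of $\mathbf H^\circ$, and suppose that its root vector maps the weight space of $\mu_i$ onto that of $\mu_j$. By (ii), the $\alpha$-string through $\mu_i$ is exactly $\{\mu_i,\mu_j\}$. So the reflection in $\alpha$ exchanges $\mu_i$ and $\mu_j$, and $i\in I$ implies $j\in I$. Thus $V_I$ is stable under $\mathbf H^\circ$, and hence under $\mathbf H=\mathbf H^\circ N_{\mathbf H}(\mathbf S)$. This contradicts the irreducibility of $\rho_{\lambda_0}$. \qed

\end{document}
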